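\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bA}{\mathbf{A}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title[Lang's theorem in mixed characteristic]
{Lang's theorem for higher local fields and two-dimensional local rings
of mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $n$-dimensional local field with algebraically closed
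last residue field is $C_n$. Over a two-dimensional complete local domain of
mixed characteristic with algebraically closed residue field, we prove that
every nonsingular form of degree $d$ in more than $d^2$ variables has a
non-trivial zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Aim of the paper}

Let $A$ be a two-dimensional complete normal local domain of mixed
characteristic $(0,p)$ with algebraically closed residue field.
Suzuki \cite{Suz} proves a duality for the $p$-primary cohomology attached to
$A$ and to its two-dimensional local fields, modelled on Serre's geometric
local class field theory \cite{Ser61}. Serre's theory has a Diophantine
foundation, namely Lang's theorem \cite{Lan52} that a complete discrete
valuation field with algebraically closed residue field is $C_1$. In dimension
two, this role is played by a purely cohomological fact: the fields in question
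have cohomological dimension $2$ (\cite{Kat79}, \cite[Theorem (5.1)]{Sai86}).
The question behind this fact is whether these fields are $C_2$.

For local fields, Greenberg \cite{Gre66} shows that $k((t))$ is $C_{i+1}$ if
$k$ is $C_i$. The analogue in mixed characteristic is false in general, since
$\Q_2$ is not $C_2$ (\cite{Ter66}). For two-dimensional local rings, the
closest results known to us concern diagonal forms over $\mathbb{C}[[x,y]]$
(Choi--Dai--Lam--Reznick \cite{CDLR82}) and quadratic forms when $2$ is
invertible (Colliot-Th\'el\`ene--Ojanguren--Parimala \cite{CTOP02}; see Hu
\cite{Hu13} for finite residue fields).

In this paper, we settle the question for local fields of every dimension.
For two-dimensional local rings of mixed characteristic, we prove the optimal
bound for all smooth complete intersections. There is no restriction on $p$,
on the singularity of the ring or on the reduction of the equations. As in
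\cite{Suz}, we let the residue field vary and regard arithmetic sets as perfect
varieties over it. Here the sets are defined by non-linear equations, and what
we use is their dimension.

We do not obtain the full $C_2$ property for local rings. For singular forms
we prove only Corollary \ref{cor:forms} and Theorem \ref{thm:approx} below.

\subsection{Notation}

A field is $C_i$ if every form of degree $d\ge1$ in more than $d^i$ variables
over it has a non-trivial zero. An $n$-dimensional local field is a field $K_n$
together with a sequence $K_n,\dots,K_0$ in which $K_j$, for $j\ge1$, is a
complete discrete valuation field with residue field $K_{j-1}$. Its last
residue field is $K_0$.

Let $\Phi=(\Phi_1,\dots,\Phi_r)$ be a system of forms of degrees
$d_1,\dots,d_r\ge1$ in $N$ variables. Let $d\Phi$ be its Jacobian matrix and set
\[
  \Delta=d_1^2+\dots+d_r^2 .
\]
A system over a field is \emph{nonsingular} if $d\Phi$ has rank $r$ at every
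non-trivial zero over an algebraic closure. Over a domain, this term refers to
the fraction field.

Let $F$ be an algebraically closed field of characteristic $p>0$. Let $(A,\m)$
be a two-dimensional complete noetherian normal local domain with residue field
$F$ whose fraction field $K$ has characteristic zero. For an algebraically
closed extension $F'$ of $F$, let $\bA(F')$ be the corresponding completed
unramified extension of $A$. A \emph{model} of $A$ is a regular integral scheme
$\X$, projective and birational over $\Spec A$, with one-dimensional closed
fiber. For $0\ne g\in\m$, let $\X/(g)$ be the closed subscheme defined by $g$.
If $\Phi$ has coefficients in $A$, let $Y\subset\PP_A^{N-1}$ be its zero scheme.

\subsection{Main theorems}

For local fields, one condition on the residue field is enough to restore
Lang's theorem:

\begin{Thm}\label{thm:field}
Let $\cK$ be a complete discrete valuation field of characteristic zero with
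residue field $k$ of characteristic $p$. If $k$ is $C_i$ and $[k:k^p]=p^i$,
then $\cK$ is $C_{i+1}$.

Consequently, every $n$-dimensional local field with algebraically closed last
residue field is $C_n$.
\end{Thm}

Our result for local rings is the following:

\begin{Thm}\label{thm:ring}
Let $R$ be a two-dimensional excellent henselian local domain of mixed
characteristic with algebraically closed residue field. Then every nonsingular
system of forms over $R$ with $N>d_1^2+\dots+d_r^2$ has a non-trivial zero.
\end{Thm}

For example, $R$ may be $W(F)[[t]]$. The bound is optimal: if $t$ is a
uniformizer of $A$ at a height one prime and $s$ lifts a uniformizer of its
residue field, then $\sum_{0\le i,j<d}s^it^jX_{ij}^d$ is nonsingular and has no
non-trivial zero.

\begin{Cor}\label{cor:forms}
A form of degree $d\ge2$ in $N$ variables over $R$ has a non-trivial zero in
each of the following cases:
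\begin{enumerate}
\item its singular locus in affine $N$-space has codimension greater than $d^2$;
\item it is diagonal and $N>d^2$;
\item $N$ exceeds a bound depending only on $d$.
\end{enumerate}
\end{Cor}

Theorem \ref{thm:ring} results from two independent statements. The first
needs no smoothness.

\begin{Thm}\label{thm:approx}
Let $\Phi$ be any system over $A$ with $N>\Delta$, and let $0\ne g\in\m$.
Then there exist an algebraically closed extension $F'$ of $F$, a model $\X$ of
$\bA(F')$ and an $A$-morphism $\X/(g)\to Y$.
\end{Thm}

\begin{Thm}\label{thm:lift}
Let $\Phi$ be a nonsingular system over $A$ with $N>d_1+\dots+d_r$. Then there
exists $0\ne g_0\in\m$ with the following property. If there is an $A$-morphism
$\X/(g_0)\to Y$ for some model $\X$ of some $\bA(F')$, then
$Y(K)\ne\emptyset$.
\end{Thm}

\subsection{Ideas of proof}

Theorem \ref{thm:field} is proved by expanding the unknowns in powers of $p$,
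as Lang does. The carries in Witt vector addition multiply the degrees of the
equations by powers of $p$. A $p$-basis with exactly $i$ elements compensates
for this.

For Theorem \ref{thm:approx}, take $q=g^a$ with $a$ large and consider the
congruences $\Phi_i(v)\equiv0 \bmod q^{d_i}$. Multiples of $q$ are trivial
solutions. We want a solution that is much less divisible than $q$ at many
valuations at once. We take a generic point of a component of largest dimension
of the space of solutions. Suppose that it vanishes to high order on a curve
$f=0$ at the closed point. Then few conditions are needed to make it divisible
by $f$, and division by $f$ produces a family of solutions of larger dimension,
a contradiction. Forcing a base locus and then removing it is the idea of
Mori's bend-and-break \cite{Mor79}.

For Theorem \ref{thm:lift}, we attach many very free rational curves to the
given morphism, following Koll\'ar--Miyaoka--Mori \cite{KMM92a} and
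Graber--Harris--Starr \cite{GHS03}. After this, the cokernel of the linearized
equation is killed by a fixed element of $A$, and Newton's method applies as in
Elkik \cite{Elk73}.

\subsection{Technical difficulties}

In equal characteristic, Weierstrass preparation replaces power series by
polynomials modulo any given divisor. This is impossible for the divisor $p=0$
of $W(F)[[t]]$. We therefore work with $A$ itself and never pass to the function
field of a curve.

The curve $f=0$ above depends on the solution and may be very singular. This
causes an error term, which we bound by the discrepancy of the valuation in
Section \ref{sec:estimate}. Valuations of large discrepancy are not controlled
by this estimate. In Section \ref{sec:neck}, we show that they are not needed,
because a long enough chain of base points of constant multiplicity is
invisible modulo $g$.

Finally, $g_0$ must be chosen before the model, and very free curves may
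degenerate in characteristic $p$. In Section \ref{sec:free}, we bound this
degeneration uniformly over all valuations.

\section{Notation and general constructions}

The length of a module is denoted by $\ell$. A vector is \emph{unimodular} if
its coordinates generate the unit ideal. The order of a vector or an ideal at a
valuation is the least order of its members.

\subsection{Varying the residue field}\label{sec:base}

We have $\bA(F')=\varprojlim_l W(F')\otimes_{W(F)}A/\m^l$, which is a ring of the
same kind as $A$ (\cite[Section 10.1]{Suz}). It is flat over $A$ and its maximal
ideal is generated by $\m$. Hence $A\to\bA(F')$ is regular (\cite{And74}), and
base change preserves models and strict normal crossing divisors. An ideal of
$\bA(F')$ is \emph{defined with $n$ parameters} if it is extended from
$\bA(F_1)$ for an algebraically closed intermediate field $F_1$ of transcendence
degree $\le n$ over $F$. We use the same words for $\bA(F')/\m^l$.

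The functor $F'\mapsto\bA(F')/\m^l$ is represented by a perfect ring scheme over
$F$ whose underlying scheme is the perfection of an affine space
(\cite{Gre61}, \cite[Appendix A]{Lip76}). An ideal of length $n$ is a closed
subgroup of dimension $n$. Dimensions of subsets of $(\bA(F')/\m^l)^N$ refer to
this structure.

\subsection{Approximation}

We recall the strong approximation theorem (\cite{Gre66}, \cite{PP75},
\cite{Pop86}). Given polynomial equations over an excellent henselian local ring
$(R,\mathfrak n)$ and $c\ge1$, there is $b\ge c$ such that every solution modulo
$\mathfrak n^b$ is congruent modulo $\mathfrak n^c$ to a solution in $R$.

\begin{Prop}\label{prop:descent}
Let $R$ be an excellent henselian local ring with completion $A$. A system of
forms over $R$ with a non-trivial zero in some $\bA(F')$ has one in $R$.
\end{Prop}

\begin{proof}
Choose $c$ such that the given zero is non-zero modulo $\m^c$, and take $b$ as
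above. The solutions modulo $\m^b$ that are non-zero modulo $\m^c$ form a
locally closed set defined over $F$. It has an $F'$-point, hence an $F$-point.
Now apply strong approximation.
\end{proof}

\subsection{Models}

Let $\X$ be a model of $A$. The components of its closed fiber are the
\emph{exceptional curves}, and they contain all closed points. Other prime
divisors are called \emph{horizontal}; these are spectra of local rings finite
over $A$. Let $x$ be a regular point of the reduced closed fiber, lying on an
exceptional curve $D$. Let $t,u$ be regular parameters at $x$ such that $t$
defines $D$. Then $\Spec\OO_{\X,x}/(u)$ is a horizontal prime divisor, which we
call a \emph{curvette} of $D$.

\begin{Prop}\label{prop:model}\mbox{}
\begin{enumerate}
\item We have $H^0(\X,\OO)=A$, and $H^2$ vanishes on coherent sheaves.
\item The intersection matrix of the exceptional curves is negative definite.
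If a real divisor $Z$ is supported on a set $S$ of exceptional curves and
$Z\cdot D\le0$ for all $D\in S$, then $Z\ge0$.
\item For every coherent sheaf $\mathcal F$, there is $c\ge0$ such that
$H^1(\X,\mathcal F\otimes M)=0$ for all line bundles $M$ of degree $\ge c$ on
every exceptional curve.
\end{enumerate}
\end{Prop}

\begin{proof}
The first two statements are standard (\cite{Lip69}). For (3), write
$\mathcal F$ as a quotient of a sum of line bundles to reduce to
$\mathcal F=\OO$. Take an exceptional divisor $Z\ge0$ with $Z\cdot D<0$ for all
$D$. The sheaf $\OO_Z$ has a filtration by line bundles on exceptional curves.
Hence, for $c$ large, $H^1(Z,M(-nZ))=0$ for all $n\ge0$. The theorem on formal
functions gives the result.
\end{proof}

\section{Local fields of mixed characteristic}

We use the theorem of Lang and Nagata (\cite{Lan52}, \cite{Nag57}): over a
$C_i$ field, $b$ forms of degree $d$ in more than $bd^i$ variables have a common
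non-trivial zero, and every algebraic extension is $C_i$.

\subsection{Expansion of forms}

Let $O$ be a complete discrete valuation ring with uniformizer $p$ and residue
field $k$, where $[k:k^p]=p^i$. Let $t=(t_1,\dots,t_i)$ lift a $p$-basis of $k$.
Fix $b\ge1$ and set
\[
  e_j=p^{b-j},\qquad \Lambda_j=\{0,\dots,e_j-1\}^i\qquad(0\le j<b).
\]
The residues of the $t^\alpha$ with $\alpha\in\Lambda_j$ form a basis of $k$ over
$k^{e_j}$. Let $y$ be a finite set of variables. The following expansion is a
version of the usual coordinates on Cohen rings; compare \cite{BS}.

\begin{Prop}\label{prop:witt}
Let $\Psi\in O[y]$ be an $O$-linear combination of $e_0$-th powers of forms of
degree $d$. Then there are forms $G_0,\dots,G_{b-1}\in O[y]$ of degree $dp^b$
such that, for any values of $y$ in $O$, the congruences
$G_j(y)\equiv0\bmod p$ for all $j$ imply $\Psi(y)\equiv0\bmod p^b$.
\end{Prop}

\begin{proof}
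Let $M_j\subset O[y]/(p^b)$ be the additive group generated by the elements
$p^lt^\alpha P^{e_l}$, where $j\le l<b$, $\alpha\in\Z_{\ge0}^i$ and $P$ is a form
of degree $dp^l$. Thus $M_b=0$. The group $O/(p^b)$ is generated by the elements
$t^\alpha a^{e_0}$ with $a\in O$, since this is true modulo $p$. Hence
$\Psi\in M_0$.

The ghost components of the Witt vector $[X]\pm[X']$ give identities
\[
  X^{p^n}\pm X'^{\,p^n}=\sum_{l=0}^np^lS_l^{\pm}(X,X')^{p^{n-l}},
\]
where $S_l^\pm$ is an integral form of degree $p^l$ and $S_0^\pm=X\pm X'$.
Therefore the map $P\mapsto p^jt^\alpha P^{e_j}$ is additive modulo $M_{j+1}$.
Also, $e_j$-th powers of the $t_\nu$ can be absorbed into $P$. By induction on
$j$, we obtain
\[
  \Psi\equiv\sum_{j<b}p^jG_j\bmod p^b,\qquad
  G_j=\sum_{\alpha\in\Lambda_j}t^\alpha P_{j\alpha}^{e_j},\qquad
  \deg P_{j\alpha}=dp^j .
\]
If $p$ divides $G_j(y)$, then it divides every $P_{j\alpha}(y)$. Then $p^jG_j(y)$
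is divisible by $p^{j+e_j}$, and $j+e_j\ge b$.
\end{proof}

\subsection{The theorem for local fields}

\begin{proof}[Proof of Theorem \ref{thm:field}]
By Cohen's structure theorem, $\cK$ is finite over the fraction field of a ring
$O$ as above. So it suffices to treat a form $\Phi$ of degree $d$ in
$N>d^{i+1}$ variables over $O$. Given $h\ge1$, take $c>hd^i$ and set $b=dc+h$.
Then $Nc>bd^i$. Substitute
\[
  X_\nu=\sum_{0\le j<c}p^j\sum_{\alpha\in\Lambda_0}t^\alpha y_{\nu j\alpha}^{e_0}
  \qquad(1\le\nu\le N)
\]
and apply Proposition \ref{prop:witt} to $\Psi=\Phi(X)$. We get $b$ forms of
degree $dp^b$ in $Ncp^{ib}>b(dp^b)^i$ variables. They have a common non-trivial
zero over $k$. Lift it to $O$, lifting $0$ to $0$. The resulting vector $X$ has
order $j<c$ and satisfies $\Phi(X)\equiv0\bmod p^b$. Thus $p^{-j}X$ is a
unimodular zero modulo $p^h$. Since $h$ is arbitrary, strong approximation gives
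a unimodular zero.

For the last assertion, we use induction on $n$. If $K_n$ and $K_{n-1}$ have the
same characteristic, then $K_n\cong K_{n-1}((t))$ and \cite{Gre66} applies.
Otherwise $K_{n-1}\cong K_0((t_1))\cdots((t_{n-1}))$ has degree $p^{n-1}$ over
its subfield of $p$-th powers, and the first assertion applies.
\end{proof}

\section{Spaces of approximate zeros}

In this section and the next, $\Phi$ is an arbitrary system of forms over $A$.

\subsection{The dimension count}

Fix an algebraically closed field $\Omega$ of infinite transcendence degree over
$F$. Let $0\ne q\in\m$, $l\ge1$ and $B=\bA(\Omega)/\m^l$. A \emph{cone} is a
non-empty closed subset of $B^N$ stable under the Teichm\"uller representatives
of $\Omega$. Every irreducible component of a cone contains $0$. Hence, if $h$ is
a morphism from a cone $U$ to a perfect algebraic group $G$ with $h(0)=0$, then
\begin{equation}\label{eq:krull}
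  \dim h^{-1}(0)\ge\dim U-\dim G .
\end{equation}
Consider the cone
\[
  V=\{v\in B^N\mid \Phi_i(v)\in q^{d_i}B\text{ for all }i\}.
\]
It is defined over $F$. Let $v_l\in V$ be a point that is generic over $F$ in a
component of largest dimension. The next inequality is the key step.

\begin{Prop}\label{prop:count}
Let $I\subset B$ be an ideal defined with $n$ parameters that contains the
coordinates of $v_l$. Then for every $f\in B$,
\[
  N\,\ell(B/(I,f))\le n+\Delta\,\ell(B/(q,f)).
\]
\end{Prop}

\begin{proof}
Let $V'=\{w\in B^N\mid fw\in V\}$. We estimate its dimension in two ways.

The cone $V'$ is defined by the conditions $\Phi_i(w)\in(q^{d_i}:f^{d_i})$. Hence
$V$ is the zero fiber of
\[
  \Phi\colon V'\to\bigoplus_i(q^{d_i}:f^{d_i})/(q^{d_i}).
\]
The $i$-th summand is the kernel of $f^{d_i}$ on $B/(q^{d_i})$. It has the same
length as the cokernel, namely
$\ell(B/(q^{d_i},f^{d_i}))\le d_i^2\,\ell(B/(q,f))$. By \eqref{eq:krull},
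\[
  \dim V'\le\dim V+\Delta\,\ell(B/(q,f)).
\]

The cone $V\cap I^{\oplus N}$ contains $v_l$ and is defined over a field of
transcendence degree $\le n$. So its dimension is at least $\dim V-n$. Applying
\eqref{eq:krull} to its projection to $((I,f)/(f))^{\oplus N}$, we get
\[
  \dim(V\cap fB^N)\ge\dim V-n-N\ell(B/(f))+N\ell(B/(I,f)).
\]
Multiplication by $f$ maps $V'$ onto $V\cap fB^N$ with fibers of dimension
$N\ell(B/(f))$. Therefore
\[
  \dim V'\ge\dim V-n+N\ell(B/(I,f)).
\]
Comparing the two estimates gives the result.
\end{proof}

\subsection{Passage to the limit}

We pass to the limit with ultraproducts, as in \cite{BDLD79}. Let $F'$ be the
ultrapower of $\Omega$ for a non-principal ultrafilter on the positive integers.
Set $A'=\bA(F')$. This ring does not depend on $q$.

\begin{Prop}\label{prop:limit}
For every $0\ne q\in\m$, there is a non-zero $v\in A'^N$ such that
$\Phi_i(v)\in q^{d_i}A'$ for all $i$ and
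\begin{equation}\label{eq:key}
  N\,\ell(A'/(I,f))\le n+\Delta\,\ell(A'/(q,f)).
\end{equation}
Here $I$ is any ideal of finite colength that is defined with $n$ parameters and
contains the coordinates of $v$, and $f\in A'$ is any element such that $(q,f)$
has finite colength.
\end{Prop}

\begin{proof}
For each $c$, the sequence $(v_l\bmod\m^c)_{l\ge c}$ defines an element of
$(A'/\m^c)^N$. These elements are compatible and give $v\in A'^N$. Since ideals
are closed, $\Phi_i(v)\in q^{d_i}A'$.

Given $I$ and $f$, choose $c$ with $\m^c\subset I$ and $\m^{c-1}\subset(q,f)$.
The ideal $I/\m^cA'$ has a tuple of generators $h$ whose Zariski closure $U$ over
$F$ has dimension $\le n$. Consider the following conditions on $(v,h,f)$ modulo
$\m^c$: the tuple $h$ lies in $U$; the ideal $(h)$ contains the coordinates of
$v$; the ideal $(q,f)$ contains $\m^{c-1}$; and $(h,f)$ and $(q,f)$ have the given
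colengths. These conditions are constructible over $F$. By \L o\'s's theorem,
they are satisfied by a triple $(v_l,h_l,f_l)$ over $\Omega$ with $l\ge c$. Apply
Proposition \ref{prop:count} to the ideal $(h_l,\m^c)$ and a lift of $f_l$. The
colengths are unchanged by Nakayama's lemma, and we get \eqref{eq:key}.

If $v$ were zero, then \eqref{eq:key} would fail for a fixed $f\in\m$ and
$I=\m^cA'$ with $c$ large.
\end{proof}

\section{Orders of vanishing on models}

Fix $0\ne g\in\m$. Choose a model of $A$ on which $\dv(g)$ has strict normal
crossing support (\cite[Tag 0BIC]{Sta}), and let $\X_0$ be its base change to
$A'$. The horizontal components of $\dv(g)$ are called \emph{branches}. The
letter $C$ denotes positive constants depending only on $\X_0$, $g$, $N$ and
$\Delta$, not always the same.

\subsection{Horizontal divisors}

Let $H$ be a reduced effective divisor on $\X_0$ having no component in common
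with $\dv(g)$. It is finite over $A'$. Set $\mu(H)=\sum_DH\cdot D$, where $D$
runs through the exceptional curves, and $H\cdot\dv(g)=\ell(\OO(H)/(g))$.

\begin{Prop}\label{prop:horizontal}\mbox{}
\begin{enumerate}
\item There is $f\in A'$ vanishing on $H$ such that
$\ell(A'/(g,f))\le H\cdot\dv(g)+C$.
\item The cokernel of $A'\to\OO(H)$ has length at most $C(1+\mu(H))^2$.
\end{enumerate}
\end{Prop}

\begin{proof}
Fix a finite set $\Sigma$ of closed points meeting every component of $\dv(g)$.
Take $c$ as in Proposition \ref{prop:model} (3) for both $\OO$ and the ideal
sheaf of $\Sigma$. Since the intersection matrix is non-degenerate, there is an
integral exceptional divisor $Z$ such that $M=\OO(-H-Z)$ has degree between $c$
and $c+C$ on every exceptional curve. Then $Z\ge0$, and its coefficients are at
most $C(1+\mu(H))$.

(1) Take a section $f\in H^0(M)\subset A'$ generating $M$ at the points of
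$\Sigma$. Then $\dv(f)=H+Z+H'$, where $H'\ge0$ is horizontal and disjoint from
the branches. Hence
\[
  \ell(A'/(g,f))=(H+H')\cdot\dv(g)=H\cdot\dv(g)+\sum_D\ord_D(g)\deg M|_D .
\]

(2) The cokernel embeds in $H^1(\OO(-H))\cong H^1(\OO_Z(-H))$. The sheaf
$\OO_Z(-H)$ has a filtration by at most $C(1+\mu(H))$ line bundles on exceptional
curves, each of degree at least $-C(1+\mu(H))$. Riemann--Roch gives the bound.
\end{proof}

\subsection{An estimate by the discrepancy}\label{sec:estimate}

Let $E$ be an exceptional curve on a model obtained from $\X_0$ by blowing up
closed points. Let $\X_s\to\dots\to\X_0$ be the sequence in which $\X_i$ is the
blow-up of the center $x_i\in\X_{i-1}$ of $\ord_E$, ending as soon as $E$ appears
as a divisor. Let $E_i$ be the $i$-th exceptional curve or its strict transform,
and $E_i^*$ its total transform on $\X_s$. Set
\[
  m_i=\ord_E(\m_{x_i}),\qquad \kappa(E)=m_1+\dots+m_s .
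\]
We have $\ord_E(g)\ge m_1\ge m_2\ge\cdots$. The number $\kappa(E)$ is the
discrepancy of $E$ over $\X_0$. For a branch $E$, we set $\kappa(E)=0$.

\begin{Prop}\label{prop:estimate}
For every $\theta>\Delta/N$, there is a constant $C_\theta$ with the following
property. Let $a\ge1$ and let $v$ be given by Proposition \ref{prop:limit} for
$q=g^a$. Then for every exceptional curve or branch $E$ as above,
\[
  \ord_E(v)\le\theta a\ord_E(g)+C_\theta\bigl(\ord_E(g)+\kappa(E)\bigr).
\]
\end{Prop}

\begin{proof}
First let $E$ be exceptional, and write $w=\ord_E(g)$ and $\kappa=\kappa(E)$.
All curvettes below are taken on $\X_s$, at distinct points each lying on only
one component of $\dv(g)$.

\emph{Step 1: numerical invariants.}
Let $\Gamma$ be a curvette of $E$ and $\Gamma_0$ its image in $\X_0$. Then
$\Gamma\cdot E_i^*=m_i$ and $\Gamma\cdot\dv(g)=w$. Let $Z_0\ge0$ be the
exceptional $\Q$-divisor on $\X_0$ such that $\Gamma_0+Z_0$ has degree zero on
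all exceptional curves. The corresponding divisor for $\Gamma$ is
\[
  Z=\pi^*Z_0+\sum m_iE_i^*,
\]
where $\pi\colon\X_s\to\X_0$. Its coefficient at $E$ is
$\alpha=\Gamma\cdot Z=\Gamma_0\cdot Z_0+\sum m_i^2$. By negative definiteness,
$\Gamma_0\cdot Z_0$ lies between $C^{-1}\mu(\Gamma_0)^2$ and
$C\mu(\Gamma_0)^2$. Also $\mu(\Gamma_0)\le w$. Hence
\begin{equation}\label{eq:alpha}
  \mu(\Gamma_0)^2\le C\alpha,\qquad \sum m_i^2\le\alpha\le Cw(w+\kappa).
\end{equation}
For $0<\varepsilon<1$, set
\[
  \lambda=\varepsilon^{-1}\max(\kappa/\alpha,\,1/w),\qquad
  n_i=\lfloor\lambda m_i\rfloor .
\]

\emph{Step 2: a curve close to $\lambda\Gamma$.}
We claim that there is a disjoint union $H$ of curvettes such that
\[
  H\cdot E_i^*=n_i,\qquad H\cdot\pi^*D=\lceil\lambda\,\Gamma_0\cdot D\rceil
\]
for all $i$ and all exceptional curves $D$ of $\X_0$. Indeed, every exceptional
curve of $\X_s$ is obtained from some $\pi^*D$ or $E_i^*$ by subtracting some of
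the $E_j^*$. The resulting prescribed intersection number with $H$ is a
non-negative integer, because the number for $\Gamma$ is non-negative and
$\lfloor x+y\rfloor\ge\lfloor x\rfloor+\lfloor y\rfloor$. Take that many
curvettes of each curve.

For a branch $D$, the number $H\cdot\pi^*D$ is a sum of some $n_i$, and
$\Gamma\cdot\pi^*D$ is the corresponding sum of the $m_i$. It follows that
$H\cdot\dv(g)\le\lambda w+C$. Let $H_0$ be the image of $H$ in $\X_0$.
Proposition \ref{prop:horizontal} (1) gives $f\in A'$ vanishing on $H$ with
\begin{equation}\label{eq:f}
  \ell(A'/(g^a,f))\le a(\lambda w+C).
\end{equation}
The curve $H_0$ has multiplicity $n_i$ at $x_i$, so
$\ell(\OO(H)/\OO(H_0))=\sum n_i(n_i-1)/2$. Also
$\mu(H_0)\le\lambda\mu(\Gamma_0)+C$. By Proposition \ref{prop:horizontal} (2)
and \eqref{eq:alpha},
\begin{equation}\label{eq:delta}
  \ell\bigl(\operatorname{Coker}(A'\to\OO(H))\bigr)\le C(1+\lambda^2\alpha).
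\end{equation}

\emph{Step 3: the order of $v$ on $H$.}
Let $Z_v=\sum_D\ord_D(v)D$, summed over the exceptional curves of $\X_s$. For
each such $D$, some coordinate of $v$ is a section of $\OO(-Z_v)$ that does not
vanish identically on $D$. Hence $Z_v\cdot D\le0$. The divisor
$Z_v-\alpha^{-1}\ord_E(v)Z$ has coefficient zero at $E$ and degree $\le0$ on the
other exceptional curves. It is effective by Proposition \ref{prop:model} (2).
Moreover
\[
  H\cdot Z=H\cdot\pi^*Z_0+\sum n_im_i\ge\lambda\alpha-\kappa .
\]
Therefore
\begin{equation}\label{eq:height}
  H\cdot Z_v\ge(\lambda-\kappa/\alpha)\ord_E(v)\ge(1-\varepsilon)\lambda\ord_E(v).
\end{equation}

\emph{Step 4: the ideal.}
Let $n$ be the number of $i$ with $n_i\ge1$. These are the first $n$ indices, and
$n\le\sum n_i^2\le\lambda^2\alpha$. The curve $H$ does not meet $E_i$ for $i>n$.
Let $I$ be the ideal of all $h\in A'$ such that $\ord_D(h)\ge\ord_D(v)$ for every
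exceptional curve $D$ of $\X_n$. Each $x_i$ lies on a curve that is defined over
any algebraically closed field of definition of $x_1,\dots,x_{i-1}$. By flat base
change, $I$ is thus defined with $n$ parameters. We have
$\ell(\OO(H)/I\OO(H))\ge H\cdot Z_v$. Since $f$ vanishes on $H$,
\eqref{eq:delta} and \eqref{eq:height} give
\[
  \ell(A'/(I,f))\ge(1-\varepsilon)\lambda\ord_E(v)-C(1+\lambda^2\alpha).
\]
Insert this and \eqref{eq:f} into \eqref{eq:key}, and divide by $N\lambda$. As
$1/\lambda\le\varepsilon w$ and $\lambda\alpha\le C\varepsilon^{-1}(w+\kappa)$,
we obtain
\[
  (1-\varepsilon)\ord_E(v)\le\frac{\Delta}{N}(1+C\varepsilon)aw
  +C\varepsilon^{-1}(w+\kappa).
\]
Taking $\varepsilon$ small in terms of $\theta$ proves the exceptional case.

\emph{Step 5: branches.}
Let $E$ be a branch. Blow up its closed point $j$ times in succession, and let
$D_j$ be the last exceptional curve. Then
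\[
  \ord_{D_j}(v)\ge j\ord_E(v),\qquad
  \ord_{D_j}(g)\le j\ord_E(g)+C,\qquad \kappa(D_j)=j .
\]
Divide the inequality for $D_j$ by $j$ and let $j\to\infty$. This gives the
inequality for $E$ after doubling $C_\theta$.
\end{proof}

\subsection{Base points modulo a divisor}\label{sec:neck}

Let $v\in A'^N$ be non-zero and $\X$ a model of $A'$. At each generic point $\xi$
of $\X/(g)$, a scalar multiple of $v$ is unimodular over $\OO_{\X,\xi}$ and
defines a morphism $\Spec\OO_{\X,\xi}/(g)\to\PP^{N-1}$. We say that $v$ is
\emph{regular on $\X/(g)$} if these morphisms extend to $\X/(g)$. Local
extensions are unique, since $\X/(g)$ has no embedded points.

\begin{Prop}\label{prop:neck}
There is a model $\X$, obtained from $\X_0$ by blowing up closed points, such
that $v$ is regular on $\X/(g)$ and
\[
  \kappa(E)\le\rho^{-1}\ord_E(v)+2\rho\ord_E(g)
\]
for every exceptional curve $E$ of $\X$ and every integer $\rho\ge1$.
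\end{Prop}

\begin{proof}
Let $x$ be a closed point of such a blow-up. Divide $v$ by local equations of
the components of $\dv(g)$ through $x$ as often as possible, and call the result
$v_x$. Say that $x$ is \emph{good} if $v_x\equiv hv'\bmod g$ for some
$h\in\OO_x$ and some unimodular $v'\in\OO_x^N$, and \emph{bad} otherwise. At a
good point, $h$ is a unit at the generic points of $\Spec\OO_x/(g)$, so $v'$
gives the required extension near $x$. A point at which the ideal of $v$ is
principal is good. Since this ideal is made invertible by finitely many blow-ups
of closed points, the process of blowing up bad points stops. Let $\X$ be the
result.

Let $E$ be an exceptional curve of $\X$. Its centers $x_1,\dots,x_s$ are all bad.
Let $r_i\ge1$ be the order of $v_i=v_{x_i}$ at $x_i$. Up to a unit,
$v_{i+1}=t^{-r_i}v_i$, where $t$ defines $E_i$ at $x_{i+1}$. Hence
$\ord_E(v)\ge\sum r_im_i$, and the indices with $r_i>\rho$ contribute at most
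$\rho^{-1}\ord_E(v)$ to $\kappa(E)$.

The restriction of $v_{i+1}$ to $E_i$ consists of the initial forms of degree
$r_i$ of $v_i$. So $r_{i+1}\le r_i$. If equality holds, then these forms are all
multiples of the $r_i$-th power of the linear form defining $x_{i+1}$. In that
case some initial form of $v_{i+1}$ is not divisible by $t$. Applying this
observation twice, we get:
\begin{equation}\label{eq:free}
  \text{if } r_i=r_{i+1}=r_{i+2},\text{ then } x_{i+2}\notin E_i .
\end{equation}

For each value $k\le\rho$, the indices with $r_i=k$ form an interval
$[i_0,i_1]$. It suffices to show that it contributes at most $2\ord_E(g)$.
Consider first those $i$ in the interval for which $x_i$ lies on the strict
transform of a component of $\dv(g)$ through $x_{i_0}$. A component with equation
$z$ accounts for at most $\ord_E(z)$. So these indices contribute at most
$\ord_E(g)$.

The remaining indices, if any, form an interval $[j,i_1]$ with $j>i_0$. Write
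$l=i_1-j$. By \eqref{eq:free}, the only component of $\dv(g)$ through $x_j$ is
$E_{j-1}$. Thus $g$ is a unit times $t^e$ at $x_j$, where $t$ defines $E_{j-1}$.
We have $m_i\le\ord_E(t)=\ord_E(g)/e$ for $i\ge j$. It remains to show that
$l+1\le e$.

By \eqref{eq:free} again, there are regular parameters $t,u$ at $x_j$ such that
$t,u/t^i$ are regular parameters at $x_{j+i}$ for $0\le i\le l$. The order at
$x_{j+l}$ is then the monomial valuation giving $t$ and $u$ the weights $1$ and
$l+1$. Its value on $v_j$ is $(l+1)k$, so the coordinates of $v_j$ lie in
$(u,t^{l+1})^k$. Suppose $l+1>e$. Then $l\ge1$. Since $v_j$ has order exactly $k$,
we get $v_j\equiv u^kv'\bmod t^{l+1}$ with $v'$ unimodular. Hence $x_j$ is good,
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Choose $\Delta/N<\theta<1$, and then $\rho>C_\theta$ so large that
$\theta'=\theta/(1-C_\theta/\rho)<1$. For $a\ge1$, take $v$ as in Proposition
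\ref{prop:estimate} and $\X$ as in Proposition \ref{prop:neck}. These two
propositions give
\[
  \ord_E(v)\le(\theta'a+C')\ord_E(g)
\]
for every component $E$ of $\dv(g)$ on $\X$, with $C'$ independent of $a$. For
$a$ large, the right-hand side is at most $(a-1)\ord_E(g)$. Now $\Phi_i(v)$ is
divisible by $g^{ad_i}$. Hence, after $v$ is made unimodular at the generic point
of $E$, the value of $\Phi_i$ is still divisible by $g$. The morphism
$\X/(g)\to\PP^{N-1}$ therefore factors through $Y$ at all generic points. As
there are no embedded points, it factors through $Y$.
\end{proof}

\section{Very free curves with uniform denominators}\label{sec:free}

Let $\Phi$ be a nonsingular system over $A$ with $N>\sum d_i$. Since Theorem
\ref{thm:lift} is trivial for linear systems, we assume that some $d_i\ge2$. Then
$Y_K$ is a smooth Fano variety of positive dimension, so it is geometrically
rationally connected (\cite{Cam92}, \cite{KMM92b}).

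\subsection{Curves and their linearized equations}

Let $O$ be an $A$-algebra, $n\ge2$ and $\varphi\in O[\tau]^N$ a vector of degree
$\le n$. For $1\le j\le n$, multiplication by $d\Phi(\varphi)$ gives a map
\[
  D_j(\varphi)\colon O[\tau]_{\le n-j}^N\to\bigoplus_iO[\tau]_{\le nd_i-j}.
\]

\begin{Def}
For $g\in A$, we call $\varphi$ a \emph{$g$-free curve of degree $n$} if
$\Phi(\varphi)=0$ and $g$ kills the cokernel of $D_2(\varphi)$.
\end{Def}

\begin{Prop}\label{prop:ramify}
Let $\varphi$ be $g$-free of degree $n$, and let $e\ge1$. Regard
$\psi(\sigma)=\varphi(\sigma^e)$ as having degree $en$. Then $g$ kills the
cokernel of $D_j(\psi)$ for $1\le j\le e+1$.
\end{Prop}

\begin{proof}
The image of $D_1(\varphi)$ contains the image of $D_2(\varphi)$ and its product
with $\tau$. So $g$ kills the cokernel of $D_1(\varphi)$. Sorting the exponents
of $\sigma$ by their classes modulo $e$ decomposes $D_j(\psi)$ into copies of
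$D_1(\varphi)$ and $D_2(\varphi)$.
\end{proof}

\begin{Prop}\label{prop:kollar}
Let $k$ be an extension of $K$ that is the fraction field of a henselian local
domain of positive dimension. For every non-trivial zero $v\in k^N$ of $\Phi$,
there is a $1$-free curve $\varphi$ over $k$ with $\varphi(0)=v$.
\end{Prop}

\begin{proof}
By Koll\'ar \cite[Theorem 1.4, Remark 1.10 and 2.3]{Kol99}, there is a
$k$-morphism $\varphi\colon\PP^1\to Y_k$ sending $0$ to the point $v$ such that
$\varphi^*T_Y$ is ample. After composing with a double cover, we may assume that
its degree $n$ is at least $2$. Let $\mathcal T$ be the kernel of the surjection
$d\Phi(\varphi)\colon\OO(n)^N\to\bigoplus\OO(nd_i)$. It is an extension of
$\varphi^*T_Y$ by $\OO\cdot\varphi$. The two homogeneous partial derivatives of
$\varphi$ define a map $\OO(1)^2\to\mathcal T$. Its image contains $\varphi$ by
Euler's identity, since $k$ has characteristic zero. Thus every map
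$\mathcal T\to\OO$ factors through $\varphi^*T_Y$ and is zero. Hence
$H^1(\mathcal T(-2))=0$ by Serre duality, and $D_2(\varphi)$ is surjective.
\end{proof}

\subsection{Uniformity in the valuation}

\begin{Prop}\label{prop:uniform}
There is $0\ne g\in\m$ with the following properties.
\begin{enumerate}
\item Let $A\to O$ be a local homomorphism and $v\in O^N$ a unimodular vector
with $\Phi(v)\equiv0\bmod g^2$. Then $g$ lies in the ideal of the $r\times r$
minors of $d\Phi(v)$.
\item Let $O$ be a henselian valuation ring containing and dominating $A$. For
every unimodular zero $v\in O^N$, there is a $g$-free curve $\varphi$ over $O$
with $\varphi(0)=v$.
\end{enumerate}
\end{Prop}

\begin{proof}
Both properties pass to multiples of $g$, so we treat them separately.

(1) By the Nullstellensatz over $K$, there are $g$ and $b$ such that all
$gX_j^b$ lie in the ideal of $A[X]$ generated by $\Phi$ and the minors of
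$d\Phi$. Evaluate at $v$ and use that $g$ is a non-unit of $O$.

(2) Suppose that every $g$ admits a counterexample $(O_g,v_g)$. Choose an
ultrafilter on $\m\setminus\{0\}$ that contains the set of non-zero multiples of
each element. Let $(O,v)$ be the ultraproduct. Then $O$ is a henselian valuation
ring containing and dominating $A$. The ring $O\otimes_AK$ is the localization
$O_{\mathfrak q}$ at a prime with $\mathfrak q\cap A=0$. Both $O_{\mathfrak q}$
and $O/\mathfrak q$ are henselian valuation rings, and $O/\mathfrak q$ is not a
field. So Proposition \ref{prop:kollar} gives a $1$-free curve $\bar\varphi$ of
some degree $n$ over the residue field of $O_{\mathfrak q}$, whose value at $0$
is the reduction of $v$.

The Jacobian of the equations $\tau^{-1}\Phi(v+\tau\chi)=0$ in the coefficients
of $\chi$ is $D_1(\bar\varphi)$ at this solution, and it is surjective. By
Hensel's lemma, $\bar\varphi$ lifts to a curve $\varphi$ over $O_{\mathfrak q}$
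with $\Phi(\varphi)=0$ and $\varphi(0)=v$. It is $1$-free by Nakayama's lemma.
Replace $\tau$ by $h\tau$ for a suitable $0\ne h\in A$, so that $\varphi$ has
coefficients in $O$. Then $\varphi$ is $g_1$-free over $O$ for some
$0\ne g_1\in\m$. By \L o\'s's theorem, there is a $g_1$-free curve of degree $n$
through $v_g$ over $O_g$ for some multiple $g$ of $g_1$. This is a contradiction.
\end{proof}

\section{Two-dimensional local rings}

We keep the assumptions of Section \ref{sec:free} and fix $g$ as in Proposition
\ref{prop:uniform}. We will prove Theorem \ref{thm:lift} with $g_0=g^{16}$.

\subsection{Setup}

Let $F'$ be any algebraically closed extension of $F$ and $\X$ a model of
$\bA(F')$. Suppose given an $A$-morphism $\X/(g^{16})\to Y$. Since $H^2$
vanishes, Grothendieck's existence theorem extends the pullback of $\OO(1)$ to a
line bundle $L$ on $\X$. Set $L'=\bigoplus_iL^{d_i}$. The morphism is given by a
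vector $v$ of $N$ sections generating $L/g^{16}L$, with $\Phi(v)=0$. When working
at a point, we tacitly trivialize $L$ and lift $v$.

\begin{Prop}\label{prop:teeth}
There is $n\ge2$ such that, for all but finitely many closed points $x\in\X$,
there is a $g$-free curve $\varphi_x$ of degree $n$ over $\widehat\OO_{\X,x}$
with $\varphi_x(0)\equiv v\bmod g^{15}$.
\end{Prop}

\begin{proof}
Let $O$ be the henselian local ring at the generic point of an exceptional
curve. By Proposition \ref{prop:uniform} (1), some minor of $d\Phi(v)$ divides
$g$ in $O$. The Hensel--Newton lemma gives an exact zero congruent to $v$ modulo
$g^{15}$. Proposition \ref{prop:uniform} (2) gives a $g$-free curve through it.
These data spread out to an \'etale neighborhood of the generic point. Its image
contains almost all closed points of the curve, and the completed local rings
agree there because $F'$ is algebraically closed. By Proposition
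\ref{prop:ramify}, the degrees for different curves may be replaced by a common
multiple.
\end{proof}

Set $\eta=g^3$. By Proposition \ref{prop:uniform} (1), the cokernel of
\[
  d\Phi(v)\colon(L/\eta^2L)^{\oplus N}\to L'/\eta^2L'
\]
is killed by $g$. Let $\mathcal N$ be its kernel. Choose a finite set $\Sigma$ of
points as in Proposition \ref{prop:teeth}, all regular on the support of
$\dv(g)$, and a curvette through each. Let $T$ be the union of these curvettes.
By Proposition \ref{prop:model} (3), we can take $\Sigma$ so large that
\[
  H^1(L(T))=H^1(L'(T))=H^1(\mathcal N(T))=0 .
\]
Since $T$ is affine, this has the following consequence:
\begin{equation}\label{eq:vanish}
\begin{minipage}{0.85\textwidth}
a coherent sheaf has vanishing $H^1$ if it contains a copy of
$L(T)^{\oplus N}$ or $L'(T)$ and agrees with it outside $T$.
\end{minipage}
\end{equation}

For $l\ge0$, define fractional ideal sheaves
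\[
  P_l=\sum_{0\le j\le l}\eta^j\OO(jT),\qquad
  Q_l=\sum_{3\le j\le l}\eta^j\OO(jT).
\]
For $l\ge3$, they equal $\OO$ and $\eta^3\OO$ outside $T$. At $x\in\Sigma$, let
$u$ be an equation of $T$ and set $\sigma=\eta/u$. Then $P_l$ is generated by
$1,\sigma,\dots,\sigma^l$, and $Q_l$ by $\sigma^3,\dots,\sigma^l$. Comparing
generators, we have $P_lP_{l'}=P_{l+l'}$ and, for $l\ge3$,
\begin{equation}\label{eq:incl}
  \eta P_l\subset\eta\OO(T)+Q_l,\qquad \eta^3\OO(T)P_{l-1}\subset Q_l .
\end{equation}
Set $m=5n$ and
\begin{gather*}
  \cP=(L\otimes P_m)^{\oplus N},\qquad \cP'=\bigoplus_iL^{d_i}\otimes P_{md_i},\\
  \cQ=(L\otimes Q_m)^{\oplus N},\qquad \cQ'=\bigoplus_iL^{d_i}\otimes Q_{md_i}.
\end{gather*}
The system $\Phi$ maps $\cP$ to $\cP'$. We will test membership in subsheaves
over the completed local rings at closed points. Note that $\Sigma$ is the set of
closed points of $T$.

\subsection{Attaching the curves}

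For $x\in\Sigma$, set $\psi_x=\varphi_x(\sigma^5)$. It lies in the completed stalk
of $\cP$ at $x$.

\begin{Prop}\label{prop:glue}
There is $w\in H^0(\cP)$ that is congruent modulo $\eta^4\cP$ to $\psi_x$ at every
$x\in\Sigma$, and to $v$ at every other closed point. It satisfies
$\Phi(w)\in g^{12}H^0(\cP')$ and $w\notin gH^0(\cP)$.
\end{Prop}

\begin{proof}
The class of $\psi_x-v$ modulo $\eta^5\cP$ is killed by $u^m$ and by $\eta^5$. So
it is a section of $\cP/\eta^5\cP$ supported at $x$. Adding these sections to
$v$, we obtain $\bar w\in H^0(\cP/\eta^5\cP)$. By \eqref{eq:incl}, multiplication
by $\eta$ on $\cP$ factors through $\eta L(T)^{\oplus N}+\cQ$. Hence $\eta$ kills
$H^1(\cP)$ by \eqref{eq:vanish}. Therefore the reduction of $\bar w$ modulo
$\eta^4$ lifts to a section $w$ of $\cP$. The last assertions follow from the
equations for $\psi_x$ and $v$, and from the unimodularity of $v$.
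\end{proof}

\begin{Prop}\label{prop:linear}
We have $g^5H^0(\cP')\subset d\Phi(w)H^0(\cP)$.
\end{Prop}

\begin{proof}
Let $\omega\in H^0(\cP')$. The sheaf $\eta L'(T)\cap\cQ'$ contains
$\eta^3L'(T)$, so its $H^1$ vanishes by \eqref{eq:vanish}. By \eqref{eq:incl},
we can therefore write
\[
  \eta\omega=\eta\omega_1+\omega_2,\qquad
  \omega_1\in H^0(L'(T)),\quad\omega_2\in H^0(\cQ').
\]
Since $H^1(\mathcal N(T))=H^1(L(T))=0$, there is $\delta_1\in H^0(L(T))^N$ such
that
\[
  d\Phi(v)\delta_1\equiv g\omega_1\bmod\eta^2L'(T).
\]
Then $\eta\delta_1\in H^0(\cP)$. We claim that
\[
  \omega_3=g\eta\omega-d\Phi(w)\eta\delta_1
\]
lies in $H^0(\cQ')$. Outside $T$, it is divisible by $\eta^3$, as required. At
$x\in\Sigma$, the vector $\eta\delta_1$ is $\sigma$ times an integral vector. The
$i$-th row of $d\Phi(w)-d\Phi(v)$ has entries in the sum of $\eta^2P_{md_i-m}$
and the span of the $\sigma^j$ with $5\le j\le md_i-m$. So the claim follows
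from \eqref{eq:incl}.

By Proposition \ref{prop:ramify}, $g$ kills the cokernel of $D_3(\psi_x)$.
Multiplying by $\sigma^3$, we find $\delta_x$ in the completed stalk of $\cQ$ with
$d\Phi(\psi_x)\delta_x=g\omega_3$. The sheaf $\cQ\cap\eta^2\cP$ contains
$\eta^3L(T)^{\oplus N}$ and agrees with $\cQ$ outside $\Sigma$. Its $H^1$
vanishes by \eqref{eq:vanish}. Hence there is $\delta_2\in H^0(\cQ)$ congruent to
$\delta_x$ modulo $\eta^2\cP$ at every $x\in\Sigma$. Then
$g\omega_3-d\Phi(w)\delta_2$ lies in $\eta^2\cP'$ at the points of $\Sigma$. It
also does outside $T$, where both terms are divisible by $\eta^3$.

Since $g^2\eta=g^5$ and $\eta^2=g^6$, we have proved
\[
  g^5H^0(\cP')\subset d\Phi(w)H^0(\cP)+g^6H^0(\cP').
\]
Nakayama's lemma finishes the proof.
\end{proof}

\subsection{Main theorem}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
Set $M=H^0(\cP)$ and $M'=H^0(\cP')$, which are finite $\bA(F')$-modules. Suppose
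that $w'\in w+g^6M$ and $\Phi(w')\in g^jM'$ with $j\ge11$. This holds for $w'=w$
by Proposition \ref{prop:glue}. By Proposition \ref{prop:linear} and Nakayama's
lemma, $d\Phi(w')M$ contains $g^5M'$. So there is $\delta\in g^{j-5}M$ with
$d\Phi(w')\delta=-\Phi(w')$. Then
\[
  \Phi(w'+\delta)\in g^{2j-10}M'\subset g^{j+1}M'.
\]
Iterating, we obtain a zero of $\Phi$ in $w+g^6M$. It is non-trivial since
$w\notin gM$. Trivializing $L$ at the generic point and clearing denominators, we
get a non-trivial zero over $\bA(F')$. Proposition \ref{prop:descent} gives one
over $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ring}]
The normalization of $R$ satisfies the same assumptions and has the same fraction
field. So we may assume that $R$ is normal. Its completion $A$ is then normal.
Take $g_0$ as in Theorem \ref{thm:lift} and apply Theorem \ref{thm:approx} to
$g_0$. We obtain a non-trivial zero over $A$, and hence over $R$ by Proposition
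\ref{prop:descent}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:forms}]
In Case (1), the restriction to a general linear subspace of dimension $d^2+1$ is
nonsingular by Bertini's theorem. In Case (2), either a coefficient is zero or
the form is nonsingular. Case (3) follows from Case (2) by Brauer's theorem
\cite{Bra45}. That theorem bounds the number of variables of a form of degree $d$
without non-trivial zeros in terms of the corresponding bounds for diagonal forms
of degrees $\le d$.
\end{proof}

\begin{thebibliography}{CTOP02}

\bibitem[And74]{And74} M. Andr\'e, \emph{Localisation de la lissit\'e formelle},
Manuscripta Math. 13 (1974).

\bibitem[BDLD79]{BDLD79} J. Becker, J. Denef, L. Lipshitz and L. van den Dries,
\emph{Ultraproducts and approximation in local rings I}, Invent. Math. 51 (1979).

\bibitem[BS]{BS} A. Bertapelle and T. Suzuki, \emph{The relatively perfect
Greenberg transform and cycle class maps}, arXiv preprint, 2020.

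\bibitem[Bra45]{Bra45} R. Brauer, \emph{A note on systems of homogeneous
algebraic equations}, Bull. Amer. Math. Soc. 51 (1945).

\bibitem[Cam92]{Cam92} F. Campana, \emph{Connexit\'e rationnelle des
vari\'et\'es de Fano}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

\bibitem[CDLR82]{CDLR82} M. D. Choi, Z. D. Dai, T. Y. Lam and B. Reznick,
\emph{The Pythagoras number of some affine algebras and local algebras},
J. Reine Angew. Math. 336 (1982).

\bibitem[CTOP02]{CTOP02} J.-L. Colliot-Th\'el\`ene, M. Ojanguren and R. Parimala,
\emph{Quadratic forms over fraction fields of two-dimensional Henselian rings and
Brauer groups of related schemes}, in: Algebra, arithmetic and geometry
(Mumbai, 2000), 2002.

\bibitem[Elk73]{Elk73} R. Elkik, \emph{Solutions d'\'equations \`a coefficients
dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. 6 (1973).

\bibitem[GHS03]{GHS03} T. Graber, J. Harris and J. Starr, \emph{Families of
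rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem[Gre61]{Gre61} M. J. Greenberg, \emph{Schemata over local rings},
Ann. of Math. 73 (1961).

\bibitem[Gre66]{Gre66} M. J. Greenberg, \emph{Rational points in Henselian
discrete valuation rings}, Publ. Math. IH\'ES 31 (1966).

\bibitem[Hu13]{Hu13} Y. Hu, \emph{Division algebras and quadratic forms over
fraction fields of two-dimensional henselian domains}, Algebra Number Theory 7
(2013).

\bibitem[Kat79]{Kat79} K. Kato, \emph{A generalization of local class field
theory by using $K$-groups I}, J. Fac. Sci. Univ. Tokyo 26 (1979).

\bibitem[Kol99]{Kol99} J. Koll\'ar, \emph{Rationally connected varieties over
local fields}, Ann. of Math. 150 (1999).

\bibitem[KMM92a]{KMM92a} J. Koll\'ar, Y. Miyaoka and S. Mori, \emph{Rationally
connected varieties}, J. Algebraic Geom. 1 (1992).

\bibitem[KMM92b]{KMM92b} J. Koll\'ar, Y. Miyaoka and S. Mori, \emph{Rational
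connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992).

\bibitem[Lan52]{Lan52} S. Lang, \emph{On quasi algebraic closure},
Ann. of Math. 55 (1952).

\bibitem[Lip69]{Lip69} J. Lipman, \emph{Rational singularities, with applications
to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES 36 (1969).

\bibitem[Lip76]{Lip76} J. Lipman, \emph{The Picard group of a scheme over an
Artin ring}, Publ. Math. IH\'ES 46 (1976).

\bibitem[Mor79]{Mor79} S. Mori, \emph{Projective manifolds with ample tangent
bundles}, Ann. of Math. 110 (1979).

\bibitem[Nag57]{Nag57} M. Nagata, \emph{Note on a paper of Lang concerning quasi
algebraic closure}, Mem. Coll. Sci. Univ. Kyoto 30 (1957).

\bibitem[PP75]{PP75} G. Pfister and D. Popescu, \emph{Die strenge
Approximationseigenschaft lokaler Ringe}, Invent. Math. 30 (1975).

\bibitem[Pop86]{Pop86} D. Popescu, \emph{General N\'eron desingularization and
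approximation}, Nagoya Math. J. 104 (1986).

\bibitem[Sai86]{Sai86} S. Saito, \emph{Arithmetic on two dimensional local
rings}, Invent. Math. 85 (1986).

\bibitem[Ser61]{Ser61} J.-P. Serre, \emph{Sur les corps locaux \`a corps
r\'esiduel alg\'ebriquement clos}, Bull. Soc. Math. France 89 (1961).

\bibitem[Sta]{Sta} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[Suz]{Suz} T. Suzuki, \emph{Arithmetic duality for two-dimensional local
rings with perfect residue field}, arXiv preprint, 2021; version of May 2023.

\bibitem[Ter66]{Ter66} G. Terjanian, \emph{Un contre-exemple \`a une conjecture
d'Artin}, C. R. Acad. Sci. Paris 262 (1966).

\end{thebibliography}

\end{document}
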